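\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theo}{Theorem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bl}{\boldsymbol{\ell}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\begin{center}
{\LARGE\bf Poisson Triple Correlation for the Rectangular Billiard with Random Aspect Ratio}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}{\large\bf Abstract}\end{center}

The energy levels of a generic integrable system are expected to be distributed locally like a Poisson process. The standard test of this conjecture of Berry and Tabor is the rectangular billiard, whose levels are the numbers $\alpha m^2+n^2$. Its pair correlation is known. The triple correlation, however, has been computed only on average over all flat tori, among which the rectangular ones have measure zero. We prove that the triple correlation of the rectangular billiard is Poissonian on average over any interval of values of $\alpha$. The proof splits the count of triples into a product of two lattice point counts for a pencil of indefinite ternary quadratic forms, and bounds the moments of these counts without logarithmic loss. It follows that every limit of the averaged spacing distribution has a density between $1-s$ and $1$, and that almost every rectangle has infinitely many spectral gaps longer than $2.16$ mean spacings.

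\medskip
\noindent{\bf Some key words:} Berry--Tabor conjecture; level spacing; Oppenheim conjecture; Poisson process; rectangular billiard; triple correlation.

\section{Introduction}

The high eigenvalues of a quantum system are believed to reflect the dynamics of its classical counterpart. Berry and Tabor (1977) conjectured that, for a generic integrable system, they behave on the scale of their mean spacing like the points of a Poisson process. The simplest example is the rectangle with sides $\pi/\sqrt{\alpha}$ and $\pi$, whose Dirichlet eigenvalues are
\[
\lambda_{m,n}(\alpha)=\alpha m^2+n^2,\qquad m,n\geq 1.
\]
Put $\rho(\alpha)=\pi/(4\sqrt{\alpha})$ and let $\Lambda_1(\alpha)\leq\Lambda_2(\alpha)\leq\cdots$ be the numbers $\rho(\alpha)\lambda_{m,n}(\alpha)$, listed with multiplicity. Weyl's law states that $\#\{i:\Lambda_i\leq T\}=T+O(\sqrt T)$, locally uniformly in $\alpha$, so the mean spacing is one. For a compactly supported function $F$ on $(0,\infty)\times[0,\infty)\times\R^{k-1}$, the averaged $k$-level correlation is
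\begin{equation}\label{eq:Rk}
R_k(F;T)=\frac1T\int_0^\infty\ \sum_{i_1,\ldots,i_k\ \mathrm{distinct}}
F\Big(\alpha,\frac{\Lambda_{i_1}}{T},\Lambda_{i_2}-\Lambda_{i_1},\ldots,\Lambda_{i_k}-\Lambda_{i_1}\Big)\dd\alpha .
\end{equation}
It is called Poissonian if $R_k(F;T)\to\int F$ as $T\to\infty$.

The case $k=2$ is well understood, even without averaging. Sarnak (1997) obtained the pair correlation for almost all flat two-dimensional tori. Eskin, Margulis and Mozes (2005) obtained it under an explicit Diophantine condition, which covers almost all rectangles. Marklof (2003) treated tori with a flux, and Kim, Marklof and Welsh (2026) treated three-dimensional boxes. The smallest gap in the spectrum of a rectangle was studied by Blomer, Bourgain, Radziwi\l\l\ and Rudnick (2017).

Results for $k\geq3$ have mostly required much more freedom than the rectangle offers. Sinai (1991) and Major (1992) averaged over infinitely many parameters. VanderKam (2000) and Blomer and Li (2023) used many variables, and Lutsko, Rome and Technau (2026) used monomials of high degree. The closest earlier work is that of Aistleitner, Blomer and Radziwi\l\l\ (2024). They proved that the triple correlation of the values of $\alpha_1m^2+\alpha_2mn+\alpha_3n^2$ is Poissonian on average over boxes of coefficients $(\alpha_1,\alpha_2,\alpha_3)$. They deduced that almost every flat torus has infinitely many gaps longer than $2.006$ mean spacings. Their theorem gives no information on the plane $\alpha_2=0$. For generic rectangles, the longest gaps known to us are those forced by the pair correlation alone, of length $3/2+10^{-9}$ (Altman and Chase, 2022).

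The rectangle presents an additional difficulty. Three levels are close when two inequalities hold. A general torus has two shape parameters, and averaging over them removes both inequalities for most triples. A rectangle has one, and the condition
\begin{equation}\label{eq:quartic}
(m_2^2-m_1^2)(n_3^2-n_1^2)-(m_3^2-m_1^2)(n_2^2-n_1^2)=O(T),\qquad m_i,n_i=O(\sqrt T),
\end{equation}
survives the average. One must therefore count asymptotically the points at which a quartic form in six variables is as small as the square root of its typical size.

Here we carry out this count and prove that the averaged triple correlation of the rectangular billiard is Poissonian. Section 2 states the result and the two counting theorems behind it. Section 3 applies it to short and long spacings. Section 4 says what remains open, and the Appendix contains the proofs.

\section{Triple Correlation with Random Aspect Ratio}

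Our main result is the case $k=3$ of the following theorem. The elementary cases $k=1,2$ are included because Section 3 needs them.

\begin{theo}\label{th:main}
Let $k\in\{1,2,3\}$. Let $F$ be a bounded, compactly supported Borel function on $(0,\infty)\times[0,\infty)\times\R^{k-1}$ that is continuous almost everywhere. Then $R_k(F;T)\to\int F$ as $T\to\infty$.
\end{theo}

In particular, for a compact interval $A\subset(0,\infty)$ of positive length and bounded intervals $I$ and $J$,
\[
\frac{1}{|A|}\int_A\frac1T\,\#\big\{(i,j,l)\text{ distinct}:\ \Lambda_i\leq T,\ \Lambda_j-\Lambda_i\in I,\ \Lambda_l-\Lambda_i\in J\big\}\dd\alpha\ \longrightarrow\ |I|\,|J|,
\]
where $|\cdot|$ denotes Lebesgue measure. The theorem also holds for Neumann boundary conditions, and hence for the desymmetrized spectrum of a rectangular torus. Indeed, there are $O(\sqrt T)$ additional levels below $T$, with $O(1)$ in each unit interval. By H\"older's inequality and Theorem \ref{th:main}, they change (\ref{eq:Rk}) by $O(T^{-1/6})$.

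To explain the proof, regard $\alpha$ as time, so that the level $\lambda_{m,n}$ moves with its own velocity $m^2$. Three levels with different velocities meet when $m_2^2$ divides the segment from $m_1^2$ to $m_3^2$ in the same ratio as $n_2^2$ divides the segment from $n_1^2$ to $n_3^2$. We take this common ratio $a$ as a new variable, much as variables are separated in the double large sieve of Bombieri and Iwaniec (1986). For $\bu\in\R^3$ define
\[
D(\bu)=u_3^2-u_1^2,\qquad Q_a(\bu)=u_2^2-u_1^2-aD(\bu)=u_2^2-(1-a)u_1^2-au_3^2 .
\]
Let $C=\{\bu:0<u_1<u_2<u_3\}$ and $N=\sqrt T$. Fix a continuous function $\psi\geq0$ with support in $[-1,1]$ and integral one. For $\m\in C\cap\Z^3$, $\n\in\Z^3$ and $\lambda_i=\alpha m_i^2+n_i^2$, we have the exact identity
\begin{equation}\label{eq:split}
\int F\Big(\alpha,\frac{\lambda_1}{T},\lambda_2-\lambda_1,\lambda_3-\lambda_1\Big)\dd\alpha
=\int_0^1G_{a,T}\Big(\frac{\m}{N},Q_a(\m);\frac{\n}{N},Q_a(\n)\Big)\dd a ,
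\end{equation}
where $F$ is extended by zero outside its domain and
\begin{equation}\label{eq:G}
G_{a,T}(\bu,s;\bv,t)=\psi(s)\int_\R F\big(\alpha,\ \alpha u_1^2+v_1^2,\ ay+\alpha s+t,\ y\big)\dd y,
\qquad \alpha=\frac{y/T-D(\bv)}{D(\bu)} .
\end{equation}
Thus (\ref{eq:quartic}) is replaced by the two separate conditions $Q_a(\m)=O(1)$ and $Q_a(\n)=O(1)$. For $0<a<1$ the form $Q_a$ is nondegenerate and indefinite, so each condition is an instance of the quantitative Oppenheim problem.

Every $Q_a$ vanishes on the four lines $m_1^2=m_2^2=m_3^2$. These lines carry as many solutions, in order of magnitude, as the expected main term, so we remove them. Let $\mathcal Z$ be the set of points of $\Z^3$ that lie on none of them, and define measures on $\R^3\times\R$ by
\[
\nu_{a,N}=\frac1N\sum_{\m\in\mathcal Z}\delta_{(\m/N,\,Q_a(\m))},\qquad \nu_a=\sigma_a\otimes\mathrm{Lebesgue}.
\]
Here $\sigma_a$ is the measure $\mathrm{d}u_1\dd u_3/(2|u_2|)$ on each half of the cone $Q_a=0$.

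\begin{theo}\label{th:equi}
Every sequence $N\to\infty$ has a subsequence along which $\nu_{a,N}\to\nu_a$ vaguely for almost every $a\in(0,1)$.
\end{theo}

The right side of (\ref{eq:split}) involves the product $\nu_{a,N}\otimes\nu_{a,N}$. To pass to the limit under the integral, we bound a moment of order greater than two. Put
\[
r_K(a;N)=\#\{\m\in C\cap\Z^3:\ m_3\leq N,\ |Q_a(\m)|\leq K\}.
\]

\begin{theo}\label{th:moment}
For $K\geq1$ and $1\leq p<3$ there is a constant $c(K,p)$ such that
\[
\int_0^1r_K(a;N)^p\dd a\leq c(K,p)\,N^p\qquad\text{for all }N\geq1.
\]
\end{theo}

The average over $a$ is essential here. Eskin, Margulis and Mozes (1998) showed that, for some irrational ternary forms, the number of solutions exceeds $N(\log N)^{1-\varepsilon}$ along a sequence of $N$. They also obtained the expected asymptotics for almost every ternary form, but our pencil is a null set. Kim (2024) treated individual Diophantine forms after removing exceptional rational lines and planes. Theorem \ref{th:moment} controls such lines and planes over the whole pencil, including the nearly rational forms and the degenerate ends $a=0$ and $a=1$. Its proof uses a division into short arcs and a passage to the dual curve, as in the work of Huxley (1994) on rational points near curves.

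\section{Application}

\subsection{Level Clustering}

Write $g_i=\Lambda_{i+1}-\Lambda_i$. For a compact interval $A\subset(0,\infty)$ of positive length, the averaged spacing distribution is
\[
P_{A,T}=\frac{1}{|A|\,T}\int_A\ \sum_{i:\,\Lambda_i\leq T}\delta_{g_i}\dd\alpha .
\]
By Weyl's law its mass and its mean tend to one, so weak limit points exist and are probability measures. The conjectured limit has density $e^{-s}=1-s+O(s^2)$. Berry and Tabor used the term level clustering for the fact that this density is largest at the origin.

\begin{theo}\label{th:small}
Every weak limit point of $P_{A,T}$ as $T\to\infty$ has a density $q$, and $1-s\leq q(s)\leq1$ for almost every $s>0$.
\end{theo}

The density therefore has the predicted value at the origin. This cannot be deduced from the pair correlation. Aistleitner, Blomer and Radziwi\l\l\ (2024) constructed a sequence with Poissonian pair correlation from one uniform point in each unit interval and a sparse family of clusters, and its spacing density vanishes at the origin.

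\subsection{Long Gaps}

The same construction shows that a Poissonian pair correlation is compatible with all gaps being at most $2$. Theorem \ref{th:main} takes rectangles past this barrier.

\begin{theo}\label{th:long}
For almost every $\alpha>0$,
\[
\limsup_{T\to\infty}\ \frac1T\sum_{i:\ \Lambda_i\leq T,\ g_i>2.16}g_i\ >\ 0 .
\]
In particular, $\Lambda_{i+1}-\Lambda_i>2.16$ for infinitely many $i$.
\end{theo}

The proof follows Aistleitner, Blomer and Radziwi\l\l\ (2024) in using the pair correlation as an upper bound for the spacing density. The gain over their constant $2.006$ comes from a three-moment inequality of Bonferroni type, of the kind studied by Kwerel (1975).

\section{Conclusion}

Averaging over the single shape parameter of a rectangle is enough to make its triple correlation Poissonian. This gives the predicted spacing density at the origin and, for almost every rectangle, gaps longer than the pair correlation can force. The result does not settle the full Berry--Tabor conjecture. We obtain neither the triple correlation for an individual $\alpha$ nor any correlation of order four or more. Unlike the proof for general tori, ours gives no rate of convergence, because Theorem \ref{th:equi} rests on a qualitative equidistribution theorem.

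\section*{Appendix}

We write $f\ll g$ for $f=O(g)$. Implied constants may depend on the test functions, the fixed sets, $K$ and $p$. We first record four elementary facts.

Summing over $m'-m$ and $m'+m$ gives
\begin{equation}\label{eq:A1}
\sum_{0\leq m<m'\leq Y,\ m'-m\leq H}(m'^2-m^2)^{-1/2}\ll (HY)^{1/2}.
\end{equation}
If $0\leq m_1<m_2<m_3$, the set $\{a\in\R:|Q_a(\m)|\leq\varepsilon\}$ has measure $2\varepsilon/D(\m)$. Given $m_1$ and $m_3$, there are at most $m_3-m_1\leq D(\m)^{1/2}$ choices of $m_2$. Hence
\begin{equation}\label{eq:A2}
\sum_{0\leq m_1<m_2<m_3\leq Y,\ m_3-m_1\leq H}\big|\{a\in\R:|Q_a(\m)|\leq\varepsilon\}\big|\ll\varepsilon(HY)^{1/2}.
\end{equation}

Next, let $g(x)=c_2x^2+c_1x+c_0$ have discriminant $\delta=c_1^2-4c_0c_2\neq0$, where $c_2=0$ is allowed. The set $\{|g|\leq\varepsilon\}$ is a union of at most two intervals, and
\begin{equation}\label{eq:A3}
\big|\{x\in\R:|g(x)|\leq\varepsilon\}\big|\ll\varepsilon|\delta|^{-1/2}.
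\end{equation}
To see this, note that $(g')^2=\delta+4c_2g$. If $8|c_2|\varepsilon\leq|\delta|$, the set is empty when $\delta<0$, and $|g'|\geq(\delta/2)^{1/2}$ on it when $\delta>0$. Otherwise its measure is $\ll(\varepsilon/|c_2|)^{1/2}\ll\varepsilon|\delta|^{-1/2}$.

Finally, let a finite set $S\subset\Z^3$ span a subspace $V$ of dimension $d$. Choose $d$ independent elements of $S$ for which the index $j$ in $V\cap\Z^3$ of the lattice they generate is largest. By Cramer's rule, all elements of $S$ have coordinates in $[-1,1]$ in this basis. Each of the $j$ cosets contains at most $3^d$ such points, so
\begin{equation}\label{eq:A4}
\#S\leq3^dj .
\end{equation}

\bigskip
\noindent{\bf Proof of Theorem \ref{th:main}}
We use Theorems \ref{th:equi} and \ref{th:moment}, which are proved independently below. By approximation from above and below, we may assume that $F$ is continuous and compactly supported on $(0,\infty)\times\R^k$. Throughout, $\alpha$ lies in a fixed compact subset of $(0,\infty)$. Let $M_k(F;T)$ be defined as in (\ref{eq:Rk}), with the levels $\lambda_{m,n}$ in place of the $\Lambda_i$. Rescaling the last $k$ variables of $F$ by $\rho(\alpha)$ reduces the theorem to
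\begin{equation}\label{eq:goal}
M_k(F;T)\to\int_0^\infty\!\!\int_0^\infty\bar F(\alpha,E)\,\rho(\alpha)^k\dd\alpha\dd E ,
\end{equation}
where $\bar F$ is the integral of $F$ over its last $k-1$ variables. For $k=1$ this is Weyl's law. We will use the formula
\begin{equation}\label{eq:rho}
\int_0^{\sqrt{E/\alpha}}\frac{\mathrm{d}u}{2\sqrt{E-\alpha u^2}}=\rho(\alpha).
\end{equation}

All lattice points that contribute have coordinates $\ll N$. Consider two distinct points $(m,n)$ and $(m',n')$ whose levels differ by $O(1)$. If they share one coordinate, then their other coordinates are $O(1)$, since a nonzero difference of two squares is bounded. There are $O(N)$ such pairs. If they share no coordinate, then $|n^2-n'^2|\ll|m^2-m'^2|$, and the admissible $\alpha$ form a set of measure
\begin{equation}\label{eq:two}
\ll|m^2-m'^2|^{-1}\ll|m^2-m'^2|^{-1/2}\,|n^2-n'^2|^{-1/2}.
\end{equation}

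{\it The case $k=2$.} By these remarks and (\ref{eq:A1}), the pairs with $|m_2^2-m_1^2|<\varepsilon T$ contribute $O(\varepsilon^{1/4})+o(1)$. For the other pairs, substitute $y=\lambda_2-\lambda_1$ for $\alpha$. The result is a Riemann sum in $u_i=m_i/N$ and $v_i=n_i/N$. Letting $T\to\infty$ and then $\varepsilon\to0$ gives the limit
\[
\int_{(0,\infty)^4}\bar F(\alpha,E)\,\frac{\mathrm{d}u_1\dd u_2\dd v_1\dd v_2}{|u_2^2-u_1^2|},
\]
where $\alpha$ and $E$ are determined by $v_i^2=E-\alpha u_i^2$. Since $4v_1v_2\dd v_1\dd v_2=|u_2^2-u_1^2|\dd\alpha\dd E$, formula (\ref{eq:rho}) gives (\ref{eq:goal}).

{\it The case $k=3$: reduction to ordered triples.} Suppose that two of the three points share a coordinate. There are $O(N)$ choices for these two. Call one of them $(m,n)$. There are $O(1)$ admissible third points sharing a coordinate with $(m,n)$. For any other third point $(m',n')$, the bound (\ref{eq:two}) is $\ll|m-m'|^{-1}|n-n'|^{-1}$. Such triples therefore contribute $O(T^{-1}N\log^2N)=o(1)$.

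We may now assume that the $m_i$ are distinct and that the $n_i$ are distinct. If $m_i<m_j$ and $n_i<n_j$ for some $i$ and $j$, these four numbers are $O(1)$, and then so are all six. Apart from $O(1)$ triples, the $m_i$ and the $n_i$ are thus oppositely ordered. Let $C^*=\{\bv:v_1>v_2>v_3>0\}$, and let $M^+(F;T)$ be the part of $M_3(F;T)$ with $\m\in C$ and $\n\in C^*$. It suffices to prove, for every $F$, that
\begin{equation}\label{eq:sixth}
M^+(F;T)\to\frac16\int_0^\infty\!\!\int_0^\infty\bar F\rho^3\dd\alpha\dd E .
\end{equation}
Indeed, relabelling the three points composes $F$ with a linear map of determinant $\pm1$ in its last two variables, which preserves $\bar F$. It also shifts the second variable by $O(1/T)$. This shift is negligible because $F$ is uniformly continuous and, by (\ref{eq:sixth}), the positive measures $M^+(\cdot\,;T)$ are bounded on compact sets.

{\it Passage to the limit.} Set $G_{a,T}=0$ outside the open set $W=(C\times\R)\times(C^*\times\R)$. Summing (\ref{eq:split}) over $\m$ and $\n$ gives
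\[
M^+(F;T)=\int_0^1I_T(a)\dd a,\qquad I_T(a)=\int G_{a,T}\dd(\nu_{a,N}\otimes\nu_{a,N}).
\]
The functions $G_{a,T}$ are bounded, uniformly in $a\in(0,1)$ and $T\geq1$. They also vanish outside a fixed bounded set. For if the integrand of (\ref{eq:G}) is nonzero and $\psi(s)\neq0$, then $s,y,t,u_1,v_1\ll1$. Since $\bv\in C^*$, we get $|\bv|\ll1$. Then $\alpha D(\bu)=y/T-D(\bv)$ gives $u_3\ll1$, and so $|\bu|\ll1$. As $Q_a(n_1,n_2,n_3)=Q_{1-a}(n_3,n_2,n_1)$, there is a constant $K$ with
\[
|I_T(a)|\ll N^{-2}\,r_K(a;KN)\,r_K(1-a;KN).
\]
By Theorem \ref{th:moment} with $p=5/2$ and the Cauchy--Schwarz inequality, the functions $I_T$ are bounded in $L^{5/4}(0,1)$. They are therefore uniformly integrable.

Let $G_{a,\infty}$ be defined by omitting the term $y/T$ in (\ref{eq:G}). It is continuous on $W$, and $G_{a,T}\to G_{a,\infty}$ uniformly on compact subsets of $W$. The boundary of $W$ is null for $\nu_a\otimes\nu_a$, because a plane through the origin meets the cone $Q_a=0$ in at most two lines. Along any subsequence supplied by Theorem \ref{th:equi}, it follows that $I_T(a)\to\int G_{a,\infty}\dd(\nu_a\otimes\nu_a)$ for almost every $a$. By uniform integrability, the integrals over $a$ converge too. The limit does not depend on the subsequence. Integrating out $t$, $y$ and $s$, we obtain
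\[
M^+(F;T)\to\int_0^1\int_{0<u_1<u_3}\int_{v_1>v_3>0}\bar F(\alpha,E)\,\frac{\mathrm{d}v_1\dd v_3}{2v_2}\,\frac{\mathrm{d}u_1\dd u_3}{2u_2}\dd a .
\]
Here $Q_a(\bu)=Q_a(\bv)=0$, $\alpha=-D(\bv)/D(\bu)$ and $E=\alpha u_1^2+v_1^2$. Consequently $v_i^2=E-\alpha u_i^2$ for $i=1,2,3$. Replace $a$ by $u_2$ and $(v_1,v_3)$ by $(\alpha,E)$, using
\[
\mathrm{d}a=\frac{2u_2\dd u_2}{D(\bu)},\qquad 4v_1v_3\dd v_1\dd v_3=D(\bu)\dd\alpha\dd E .
\]
The measure becomes $\mathrm{d}\alpha\dd E\prod_{i=1}^3\mathrm{d}u_i/(2v_i)$ on $0<u_1<u_2<u_3<\sqrt{E/\alpha}$. Formula (\ref{eq:rho}) now gives (\ref{eq:sixth}). \hfill$\Box$

\bigskip
\noindent{\bf Proof of Theorem \ref{th:equi}}
Call $\Omega=\{r\boldsymbol\omega:|\boldsymbol\omega|=1,\ 0\leq r<h(\boldsymbol\omega)\}$ a star body if $h$ is continuous and positive on the unit sphere. We use the following theorem of Dani and Margulis (1993, Corollary 5). Let $Q$ be a nondegenerate indefinite ternary quadratic form that is not a multiple of a rational form. Then, for every star body $\Omega$ and every bounded open interval $I$,
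\[
\liminf_{N\to\infty}\ \frac{\#\{\m\in\Z^3\cap N\Omega:Q(\m)\in I\}}{\mathrm{vol}\{\mathbf x\in N\Omega:Q(\mathbf x)\in I\}}\geq1 .
\]
The volume is asymptotic to $N|I|$ times the integral of $1/|\nabla Q|$ over the part of the cone $Q=0$ inside $\Omega$ (Eskin, Margulis and Mozes, 1998). For $Q=Q_a$ this integral is $\sigma_a(\Omega)$.

Let $a$ be irrational and $\varepsilon>0$. Choose a star body $\Omega'\subset\Omega$ with $\sigma_a(\Omega\setminus\Omega')\leq\varepsilon$ whose radial function is at most $\varepsilon$ in the eight directions $(\pm1,\pm1,\pm1)$. Only $O(1+\varepsilon N)$ integer points of $N\Omega'$ lie outside $\mathcal Z$. Applying the theorem to $\Omega'$ and letting $\varepsilon\to0$, we get
\begin{equation}\label{eq:lower}
\liminf_{N\to\infty}\nu_{a,N}(\Omega\times I)\geq\nu_a(\Omega\times I).
\end{equation}
We claim that, for $J=[\kappa,1-\kappa]$ with $0<\kappa<1/2$,
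\begin{equation}\label{eq:upper}
\limsup_{N\to\infty}\int_J\nu_{a,N}(\Omega\times I)\dd a\leq\int_J\nu_a(\Omega\times I)\dd a .
\end{equation}
If $|m_2|$ is not strictly between $|m_1|$ and $|m_3|$, then $|Q_a(\m)|\geq\kappa(|m_2^2-m_1^2|+|m_2^2-m_3^2|)$ for $a\in J$. Only $O(1)$ such points of $\mathcal Z$ contribute. Among the other points, those with $|D(\m)|<\varepsilon N^2$ have $\big||m_3|-|m_1|\big|<\varepsilon^{1/2}N$. By (\ref{eq:A2}) and symmetry, they contribute $O(\varepsilon^{1/4})$.

If $|D(\m)|\geq\varepsilon N^2$, the set $\{a:Q_a(\m)\in I\}$ is an interval of length $|I|/|D(\m)|$. It lies within $O(\varepsilon^{-1}N^{-2})$ of $a(\m)=(m_2^2-m_1^2)/D(\m)$. These points give a Riemann sum whose upper limit is at most
\[
|I|\int_{\{\bu\in\Omega:\ a(\bu)\in J\}}\frac{\mathrm{d}\bu}{|D(\bu)|}=|I|\int_J\sigma_a(\Omega)\dd a .
\]
The equality follows by substituting $a=a(\bu)$ for $u_2$. This proves (\ref{eq:upper}).

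By (\ref{eq:lower}) and dominated convergence, the positive part of $\nu_a(\Omega\times I)-\nu_{a,N}(\Omega\times I)$ tends to zero in $L^1(J)$. By (\ref{eq:upper}), so does the negative part. A diagonal argument gives a subsequence along which, for almost every $a\in(0,1)$, we have $\nu_{a,N}(\Omega\times I)\to\nu_a(\Omega\times I)$ for a countable dense family of $h$ and all $I$ with rational endpoints.

Fix such an $a$. The quantity $\nu_a(\Omega\times I)$ is continuous in $h$ and in the endpoints of $I$. By monotonicity, every vague limit point of $\nu_{a,N}$ agrees with $\nu_a$ on all sets $\Omega\times I$. These sets are closed under intersection, exhaust $\R^3\times\R$ and generate its Borel sets. Every vague limit point therefore equals $\nu_a$. \hfill$\Box$

\bigskip
\noindent{\bf Proof of Theorem \ref{th:moment}}
Let $X$ be a power of two and put
\[
S(a)=\{\m\in C\cap\Z^3:\ X/2<m_3\leq X,\ |Q_a(\m)|\leq K\}.
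\]
By Minkowski's inequality it suffices to show that $\|\#S\|_p\ll X$, with norms taken on $(0,1)$. No implied constant below depends on $a$.

{\it Step 1: short arcs.} Write $\m=m_3(\xi,\eta,1)$, so that $1/X\leq\xi<\eta<1$. For $1\leq i<X$, let $S_i=S_i(a)$ consist of the points of $S(a)$ with $i/X\leq\xi<(i+1)/X$. Put $\phi(\xi)=\{a+(1-a)\xi^2\}^{1/2}$. On $[0,1]$,
\[
\phi\geq\max(\xi,a^{1/2}),\qquad 0\leq\phi'\leq1,\qquad 0\leq\phi''=a(1-a)\phi^{-3}\leq\phi^{-1}.
\]
Since $Q_a(\m)=m_3^2\{\eta^2-\phi(\xi)^2\}$, the points of $S(a)$ satisfy
\begin{equation}\label{eq:near}
|\eta-\phi(\xi)|\ll\frac{1}{X^2\{\eta+\phi(\xi)\}}\leq\frac1X .
\end{equation}
If $\m,\m'\in S_i$, the vectors $\mathbf w=\m/m_3$ and $\mathbf w'=\m'/m_3'$ therefore differ by $O(1/X)$. Let $B_a$ be the symmetric bilinear form of $Q_a$. Then $2B_a(\mathbf w,\mathbf w')=Q_a(\mathbf w)+Q_a(\mathbf w')-Q_a(\mathbf w-\mathbf w')\ll X^{-2}$. Hence
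\begin{equation}\label{eq:pair}
|\m\times\m'|\ll X,\qquad B_a(\m,\m')\ll1\qquad(\m,\m'\in S_i).
\end{equation}

{\it Step 2: sets that span $\R^3$.} On the $i$th interval we have $\phi\geq\theta_i$, where $\theta_i=(i/X)^{1/2}a^{1/4}$. By (\ref{eq:near}) and the bound on $\phi''$, the points $(\xi,\eta)$ coming from $S_i$ lie within $O(X^{-2}\theta_i^{-1})$ of a tangent line to the graph of $\phi$. They thus lie in a parallelogram of area $O(X^{-3}\theta_i^{-1})$. Any three vectors of $S_i$ then have determinant $O(1/\theta_i)$. If $S_i$ spans $\R^3$, (\ref{eq:A4}) gives $\#S_i\ll1/\theta_i$. These sets contribute $\ll\sum_i1/\theta_i\ll Xa^{-1/4}$ to $\#S(a)$, and this has $L^p$ norm $O(X)$.

Let $z_0$ be a large power of two, depending only on $K$. The sets with $\#S_i<z_0$ contribute $O(X)$. From now on, let $z\geq z_0$ be a power of two, and consider the sets with $z\leq\#S_i<2z$ that span a line or a plane.

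{\it Step 3: sets that span a line.} Let $U_z^{(1)}(a)$ be their number. Such a set consists of positive multiples of a primitive vector $\bv\in C$, and one of the multipliers is at least $z$. Hence $v_3\leq X/z$ and $|Q_a(\bv)|\leq K/z^2$. The vector $\bv$ determines $i$, so (\ref{eq:A2}) gives
\begin{equation}\label{eq:U1}
\int_0^1U_z^{(1)}(a)\dd a\ll Xz^{-3}.
\end{equation}

{\it Step 4: sets that span a plane.} Let $\bl\in\Z^3$ be a primitive normal vector of the plane. By (\ref{eq:A4}) there are $\m,\m'\in S_i$ with $\m\times\m'=\pm j\bl$ and $j\geq z/9$. Lagrange's identity for the diagonal form $Q_a$ reads
\[
B_a(\m,\m')^2-Q_a(\m)Q_a(\m')=j^2P_{\bl}(a),\qquad
P_{\bl}(a)=a\ell_1^2-a(1-a)\ell_2^2+(1-a)\ell_3^2 .
\]
Together with (\ref{eq:pair}), this yields
\begin{equation}\label{eq:dual}
|\bl|\ll X/z,\qquad|P_{\bl}(a)|\ll z^{-2}.
\end{equation}
In particular $z\ll X$. If $\ell_2=0$, then $\ell_1\ell_3\neq0$ and $P_{\bl}(a)\geq1$, which is impossible for large $z_0$. We may therefore write $\ell_2=-L$ with $L\geq1$, so that the plane is $Lm_2=\ell_1m_1+\ell_3m_3$. The discriminant of the quadratic polynomial $P_{\bl}$ is
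\[
\Delta(\bl)=\{L^2-(\ell_1+\ell_3)^2\}\{L^2-(\ell_1-\ell_3)^2\}.
\]
Let $U_z^{(2)}(a)$ count the sets with $\Delta(\bl)\neq0$, and let $U_z^{(3)}(a)$ count those with $\Delta(\bl)=0$.

{\it Step 5: planes with $\Delta(\bl)\neq0$.} Fix $\bl$ and $a$ satisfying (\ref{eq:dual}), with $P_{\bl}(a)\neq0$. Every point of $S(a)$ in the plane satisfies $|g(\xi)|\leq4K/X^2$, where
\[
g(\xi)=L^{-2}(\ell_1\xi+\ell_3)^2-(1-a)\xi^2-a .
\]
The discriminant of $g$ is $4P_{\bl}(a)/L^2$. By (\ref{eq:A3}) and (\ref{eq:dual}), the number of indices $i$ that belong to this plane is
\[
\ll1+LX^{-1}|P_{\bl}(a)|^{-1/2}\ll z^{-1}|P_{\bl}(a)|^{-1/2}.
\]
Split the set where $|P_{\bl}|\ll z^{-2}$ dyadically according to the size of $|P_{\bl}|$, and apply (\ref{eq:A3}) to $P_{\bl}$. The integral of the last bound over this set is then $\ll z^{-2}|\Delta(\bl)|^{-1/2}$.

It remains to sum over $|\bl|\leq Y$, where $Y\ll X/z$. Taking $\ell_1+\ell_3$ and $\ell_1-\ell_3$ as variables,
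\[
\sum_{\bl}|\Delta(\bl)|^{-1/2}\leq\sum_{1\leq L\leq Y}\Big(\sum_{|h|\leq2Y,\ |h|\neq L}|L^2-h^2|^{-1/2}\Big)^2
\ll\sum_{1\leq L\leq Y}\Big(1+\log\frac YL\Big)^2\ll Y .
\]
Consequently,
\begin{equation}\label{eq:U2}
\int_0^1U_z^{(2)}(a)\dd a\ll Xz^{-3}.
\end{equation}

{\it Step 6: planes with $\Delta(\bl)=0$.} Now $L=e_1\ell_1+e_3\ell_3$ for some signs $e_1,e_3\in\{\pm1\}$. With $b=e_3\ell_3/L$,
\[
P_{\bl}(a)=L^2(a-b)^2,\qquad m_2=(1-b)e_1m_1+be_3m_3\quad(\m\in S_i).
\]
By (\ref{eq:dual}) we have $|La-Lb|\ll1/z$, which is less than one for large $z_0$. As $Lb$ is an integer, $0\leq b\leq1$. The values $b=0$ and $b=1$ are excluded by $0<m_1<m_2<m_3$. Hence $b(1-b)\geq1/(2L)$.

For $\m\in S_i$, put $H=|e_3m_3-e_1m_1|\geq m_3-m_1$. Then $D(\m)\leq2XH$ and
\[
-b(1-b)H^2=Q_b(\m)=Q_a(\m)+(a-b)D(\m).
\]
Since $L\ll X/z$ and $H\geq1$, it follows that $H^2\ll L+XH/z\ll XH/z$. Thus every $\m\in S_i$ has $m_3-m_1\ll X/z$.

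This has two consequences. First, $X-i\ll X/z$, so $zU_z^{(3)}(a)\ll X$ for every $a$. Second, $zU_z^{(3)}(a)$ is at most the number of $\m\in S(a)$ with $m_3-m_1\ll X/z$. By (\ref{eq:A2}), its integral over $a$ is $\ll Xz^{-1/2}$. Interpolating between the two bounds gives
\begin{equation}\label{eq:U3}
\|zU_z^{(3)}\|_p\ll Xz^{-1/(2p)}.
\end{equation}

{\it Step 7: summation.} Since $U_z^{(1)}+U_z^{(2)}\leq X$, the bounds (\ref{eq:U1}) and (\ref{eq:U2}) give
\[
\big\|z\big(U_z^{(1)}+U_z^{(2)}\big)\big\|_p\ll z\big(X^{p-1}\cdot Xz^{-3}\big)^{1/p}=Xz^{1-3/p}.
\]
For $p<3$, this bound and (\ref{eq:U3}) are both summable over the powers of two $z\geq z_0$. Together with Step 2, they show that $\|\#S\|_p\ll X$. \hfill$\Box$

\bigskip
\noindent{\bf Proof of Theorem \ref{th:small}}
Let $P$ be a weak limit point, and let $f\geq0$ be continuous with compact support in $\R$. Since $f(g_i)\leq\sum_{j\neq i}f(\Lambda_j-\Lambda_i)$, the case $k=2$ of Theorem \ref{th:main} gives $\int f\dd P\leq\int f(s)\dd s$. So $P$ has a density $q\leq1$.

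If $f$ is supported in $(0,\infty)$, then
\[
f(g_i)\geq\sum_{j\neq i}f(\Lambda_j-\Lambda_i)\big(1-\#\{l\neq i,j:\ \Lambda_i\leq\Lambda_l\leq\Lambda_j\}\big),
\]
because every term with $j\neq i+1$ is at most zero. The cases $k=2$ and $k=3$ now give $\int f\dd P\geq\int f(s)(1-s)\dd s$. \hfill$\Box$

\bigskip
\noindent{\bf Proof of Theorem \ref{th:long}}
Let $x=1.84$, and let $T\to\infty$ through the integers. Take $(\alpha,E)$ uniformly distributed on $A\times[0,T]$, and let $Z$ be the number of levels $\Lambda_i$ in $(E,E+x]$. For every integer $Z\geq0$,
\[
\mathbf 1\{Z=0\}\geq-\frac{(Z-1)(Z-3)(Z-4)}{12}=1-Z+\frac{5}{12}Z(Z-1)-\frac1{12}Z(Z-1)(Z-2).
\]
A tuple of levels with diameter $d$ lies in $(E,E+x]$ for a set of real $E$ of measure $(x-d)_+$. The integral of this weight over the $k-1$ differences is $x^k$. Tuples within $\varepsilon T$ of the ends of $[0,T]$ contribute $O(\varepsilon)$ in the limit, by Theorem \ref{th:main}. The same theorem then shows that the $k$th factorial moment of $Z$ tends to $x^k$ for $k\leq3$.

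By Weyl's law, the gaps below $T$ are $O(\sqrt T)$. Hence $\Pr(Z=0)=\int(s-x)_+\dd P_{A,T}(s)+o(1)$, and
\[
\liminf_{T\to\infty}\int(s-x)_+\dd P_{A,T}(s)\geq\frac{(2-x)(x^2-3x+6)}{12}>0.0515 .
\]
As in the preceding proof, the case $k=2$ bounds the contribution of $s\leq2.16$ by
\[
\tfrac12(2.16-x)^2+o(1)=0.0512+o(1).
\]
Let $V_T(\alpha)$ be the normalized sum in the statement of the theorem. We have shown that $\liminf|A|^{-1}\int_AV_T\dd\alpha\geq0.0003$. The functions $V_T$ are uniformly bounded on $A$, so the reverse Fatou lemma gives $|A|^{-1}\int_A\limsup V_T\dd\alpha\geq0.0003$. This holds for every interval $A$. By the Lebesgue differentiation theorem, $\limsup V_T(\alpha)\geq0.0003$ for almost every $\alpha$. \hfill$\Box$

\bigskip
\noindent{\bf Derivation of Equation (\ref{eq:split})}
For $\m\in C\cap\Z^3$, the function $a\mapsto Q_a(\m)$ is affine with slope $-D(\m)$. It is at least $3$ at $a=0$ and at most $-3$ at $a=1$. Therefore
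\[
\int_0^1\psi\{Q_a(\m)\}\dd a=\frac{1}{D(\m)} .
\]
On the left side of (\ref{eq:split}), substitute $y=\lambda_3-\lambda_1=\alpha D(\m)+D(\n)$, so that $\mathrm{d}\alpha=\mathrm{d}y/D(\m)$. Replace $1/D(\m)$ by the integral above. For every $a$ we have
\[
\lambda_2-\lambda_1=ay+\alpha Q_a(\m)+Q_a(\n),
\]
and (\ref{eq:split}) follows. \hfill$\Box$

\section*{References}
\begin{description}\setlength{\itemsep}{0pt}
\item Aistleitner, C., Blomer, V. and Radziwi\l\l, M. (2024). Triple correlation and long gaps in the spectrum of flat tori. {\it J. Eur. Math. Soc.} 26, 41--74. arXiv:1809.07881.
\item Altman, D. and Chase, Z. (2022). On the smallest gap in a sequence with Poisson pair correlations. Preprint.
\item Berry, M. V. and Tabor, M. (1977). Level clustering in the regular spectrum. {\it Proc. Roy. Soc. London A} 356, 375--394.
\item Blomer, V., Bourgain, J., Radziwi\l\l, M. and Rudnick, Z. (2017). Small gaps in the spectrum of the rectangular billiard. {\it Ann. Sci. \'Ec. Norm. Sup\'er.} 50, 1283--1300.
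\item Blomer, V. and Li, J. (2023). Correlations of values of random diagonal forms. {\it Int. Math. Res. Not.}
\item Bombieri, E. and Iwaniec, H. (1986). On the order of $\zeta(1/2+it)$. {\it Ann. Scuola Norm. Sup. Pisa} 13, 449--472.
\item Dani, S. G. and Margulis, G. A. (1993). Limit distributions of orbits of unipotent flows and values of quadratic forms. {\it Adv. Soviet Math.} 16, Part 1, 91--137.
\item Eskin, A., Margulis, G. and Mozes, S. (1998). Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture. {\it Ann. of Math.} 147, 93--141.
\item Eskin, A., Margulis, G. and Mozes, S. (2005). Quadratic forms of signature $(2,2)$ and eigenvalue spacings on rectangular 2-tori. {\it Ann. of Math.} 161, 679--725.
\item Huxley, M. N. (1994). The rational points close to a curve. {\it Ann. Scuola Norm. Sup. Pisa} 21, 357--375.
\item Kim, W. (2024). Moments of Margulis functions and indefinite ternary quadratic forms. Preprint.
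\item Kim, W., Marklof, J. and Welsh, M. (2026). Values of ternary quadratic forms at integers and the Berry--Tabor conjecture for 3-tori. arXiv:2601.03209.
\item Kwerel, S. M. (1975). Bounds on the probability of the union and intersection of $m$ events. {\it Adv. Appl. Probab.} 7, 431--448.
\item Lutsko, C., Rome, N. and Technau, N. (2026). Poissonian correlations of $\alpha n^d$ mod $1$. arXiv:2605.06974.
\item Major, P. (1992). Poisson law for the number of lattice points in a random strip with finite area. {\it Probab. Theory Related Fields} 92, 423--464.
\item Marklof, J. (2003). Pair correlation densities of inhomogeneous quadratic forms. {\it Ann. of Math.} 158, 419--471.
\item Sarnak, P. (1997). Values at integers of binary quadratic forms. {\it CMS Conf. Proc.} 21, 181--203.
\item Sinai, Ya. G. (1991). Poisson distribution in a geometric problem. {\it Adv. Soviet Math.} 3, 199--214.
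\item VanderKam, J. M. (2000). Correlations of eigenvalues on multi-dimensional flat tori. {\it Comm. Math. Phys.} 210, 203--223.
\end{description}

\end{document}
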